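\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\bn}{\{-1,1\}^n}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}

\title{The Chow Parameters Problem in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear threshold function $f$ on $\bn$ is determined by its $n+1$ Fourier coefficients of degree at most one, its \emph{Chow parameters}. De, Diakonikolas, Feldman and Servedio showed how to recover an $\eps$-approximation of $f$ from these numbers in randomized time $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$.

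We give a deterministic algorithm that runs in time $(n+\eps^{-15/4})\cdot\polylog(n/\eps)$, which is at most $\tilde O(n)+O(\eps^{-4})$. The dependence on $n$ is optimal up to logarithmic factors. A variant runs in parallel time $\polylog(n/\eps)$.

There are two main ingredients: (1) a rescaled perceptron algorithm that reconstructs $f$ after computing the Chow parameters of only $\polylog(1/\eps)$ smoothed threshold functions, however large $n$ is; (2) an algorithm that carries out each of these computations at a cost polylogarithmic in the required precision.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation.}

A \emph{linear threshold function} (LTF) is a function $f(x)=\sign(w_0+w_1x_1+\dots+w_nx_n)$ on $\bn$. Put $x_0=1$. The \emph{Chow parameters} of $g:\bn\to\R$ are the numbers $\widehat g(i)=\E[g(x)x_i]$ for $0\le i\le n$, where $x$ is uniform. We write $\chi_g$ for the vector they form. Chow \cite{Chow} proved that no other Boolean function shares the Chow parameters of an LTF. His proof gives no way of finding the weights.

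\begin{quote}
{\bf The Chow Parameters Problem.} From $\eps>0$ and a sufficiently accurate estimate of $\chi_f$, where $f$ is an unknown LTF, compute the weights of an LTF $f^*$ with $\Pr[f(x)\ne f^*(x)]\le\eps$.
\end{quote}

\noindent{\bf Motivation and prior work.}
The problem comes from circuit design. It also arises in voting theory, where it asks for weights that give each voter a prescribed influence; see \cite{OS,DDFS} for its history. O'Donnell and Servedio \cite{OS} solved it in time $\poly(n)\cdot 2^{2^{\tilde O(1/\eps^2)}}$. The fastest published algorithm that we know of is due to De, Diakonikolas, Feldman and Servedio \cite{DDFS}. It is randomized and takes time $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$, and its authors asked whether $\poly(n/\eps)$ time is possible.

Later work has treated polynomial threshold functions \cite{DK} and has given fully polynomial algorithms for learning LTFs on the cube with noise \cite{CKSV,DIM}. Those learners use labeled examples, which we do not have. In the forward direction, Chen, Ma, Mao and Zhang \cite{CMMZ} estimate $\widehat f(0)$ from the weights to within $\pm\eps$ in time $\tilde O(n+1/\eps)$. We ask whether the inverse problem also has a running time of this additive form.

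\subsection{Our results.}

We show that it does.

\begin{theorem}[Main, informal statement]\label{thm:main}
There is a deterministic algorithm that solves the Chow Parameters Problem in time
\[
(n+\eps^{-15/4})\cdot\polylog(n/\eps)\ \le\ \tilde O(n)+O(\eps^{-4}).
\]
The problem can also be solved in deterministic parallel time $\polylog(n/\eps)$ with $\tilde O(n)+O(\eps^{-8})$ work.
\end{theorem}

The required input accuracy and the bound on the output weights are those of \cite{DDFS}; Theorem~\ref{thm:formal} is the formal statement. For $\eps\ge n^{-4/15}$ the running time is, up to logarithmic factors, the time needed to write down the answer. We do not claim that the exponent $15/4$ is optimal. Under a conjecture of Jain, Sah and Sawhney \cite{JSS}, the same algorithm runs in time $(n+\eps^{-2})\cdot\polylog(n/\eps)$.

\medskip\noindent{\bf Techniques.}
The algorithm of \cite{DDFS} matches the Chow parameters of $f$ to an accuracy $\kappa$ that is quasi-polynomially small in $\eps$. It pays $\poly(1/\kappa)$ both in the number of iterations and in the sampling done in each iteration. A general cutting plane method would make the number of iterations logarithmic in $1/\kappa$, but at least linear in $n$. We use the geometry of the cube to bring this number down to $\polylog(1/\kappa)$, with no dependence on $n$. We replace sampling by a sparse convolution algorithm, whose cost is controlled by a structural result about subset sums.

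\subsection{The structural result.}

For $u\in\R^n$ let
\[
c(u)=\int_0^1\prod_{i=1}^n\cos^2(\pi u_it)\,dt .
\]
If $u$ is an integer vector, this is the probability that $u\cdot x=u\cdot x'$ for independent uniform $x,x'$. The next theorem says that a linear form with many collisions has few possible values, even if we count very unlikely ones.

\begin{theorem}[Structural result]\label{thm:range}
Let $\gamma=15/4$.
\begin{enumerate}
\item[(i)] For $a\in\Z^n$, the form $a\cdot x$ takes at most $c(a)^{-\gamma}$ values on $\bn$.
\item[(ii)] Let $b$ exceed a suitable absolute constant, and let $u\in\R^n$ have $c(u)\ge e^{-b/2}$. Then at most $O(b^{\gamma+1}c(u)^{-\gamma})$ integers $k$ satisfy $\Pr[|u\cdot x-k|\le b]\ge e^{-b}$.
\end{enumerate}
\end{theorem}

\noindent{\bf Discussion.}
Inequalities of this kind were introduced by Nederlof, Pawlewicz, Swennenhuis and W\k{e}grzycki \cite{NPSW}. Let $\rho$ be the largest point probability of $a\cdot x$. Jain, Sah and Sawhney \cite{JSS} bound the number of values by $\exp(O(\sqrt{n\log(1/\rho)}))$, which depends on $n$ and so does not serve our purpose. They conjecture the bound $\rho^{-2}$. Since $c(a)\le\rho$, their conjecture implies (i) with $\gamma=2$. Once (i) is granted, all our other arguments are valid for any fixed $\gamma\ge2$.

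\subsection{The algorithmic components.}

Let $Q(X)=\sup_t\Pr[t\le X\le t+1]$ be the concentration function of a real random variable $X$. Throughout, $Z$ is a standard Gaussian independent of $x$. Numbers are dyadic rationals in fixed-point notation, and time is counted in bit operations on a random access machine.

\begin{theorem}[High-precision counting]\label{thm:count}
There is a deterministic algorithm {\tt SmoothChow} that, given $B\ge\log_2n$ and $B$-bit numbers $w_1,\dots,w_n,t$, computes all Chow parameters of
\[
g(x)=\E_Z[\sign(w\cdot x-t+Z)]
\]
to within $\pm2^{-B}$ in time $(n+Q(w\cdot x)^{-\gamma})\cdot\poly(B)$.
\end{theorem}

Our reconstruction algorithm works with whatever accuracy determines the particular target $f$. Call a function \emph{bounded} if its values lie in $[-1,1]$. Let $\dist(f,g)=\E|f-g|$, and let $\|\cdot\|$ be the Euclidean norm.

\begin{definition}
An LTF $f$ is \emph{$(\eta,\kappa)$-robust} if every bounded $g$ with $\|\chi_f-\chi_g\|\le\kappa$ has $\dist(f,g)\le\eta$.
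\end{definition}

\begin{theorem}[Main algorithmic result]\label{thm:alg}
Let $\kappa=2^{-\Lambda}\le\eta\le2^{-10}$ be powers of two, and let $f$ be an $(\eta,\kappa)$-robust LTF. There is a deterministic algorithm with the following guarantee. Given $\eta$, $\kappa$ and a vector $\alpha$ of $O(\log(n/\kappa))$-bit numbers with $\|\alpha-\chi_f\|\le\kappa$, it outputs an LTF $f^*$ with $\Pr[f\ne f^*]\le2^{10}\eta$, whose weights form an integer vector of norm $O(\sqrt n/\kappa)$. It calls {\tt SmoothChow} $O(\Lambda^{13})$ times and runs in total time $(n+\eta^{-\gamma})\cdot\polylog(n/\kappa)$.
\end{theorem}

\noindent{\bf Discussion.}
In the same situation, \cite[Theorem~10]{DDFS} gives time $\tilde O(n^2/\kappa^4)$ and weights of norm $O(\sqrt n/\kappa^3)$.

Our inner loop is the modified perceptron of Blum, Frieze, Kannan and Vempala \cite{BFKV}. Rescaling along the vectors it finds is the idea of Dunagan and Vempala \cite{DV}, and determinant potentials for such methods appear in \cite{DVZ}. In these works the number of rescalings grows with the dimension. Our point is that on the cube polylogarithmically many rescalings already halve the error. The property of the cube behind this is Fact~\ref{fact:hw}. Diakonikolas, Iakovidis and Ma \cite{DIM} use the same property, for a different algorithm, to remove the dimension from an error bound.

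\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} lists the tools we quote. Sections~\ref{sec:range}, \ref{sec:count} and~\ref{sec:alg} prove Theorems~\ref{thm:range}, \ref{thm:count} and~\ref{thm:alg}. Section~\ref{sec:main} deduces the main results, and Section~\ref{sec:open} discusses what remains open.

\section{Mathematical Preliminaries}\label{sec:prelim}

We write $t_+=\max(t,0)$ and $t_-=\max(-t,0)$.

\subsection{Probabilistic facts.}

We use Hoeffding's bound $\Pr[|u\cdot y|\ge t]\le2e^{-t^2/(2\|u\|^2)}$ for independent mean-zero $y_i\in[-1,1]$. Adding an independent summand never increases $Q$.

\begin{fact}[Esseen \cite{Esseen}]\label{fact:esseen}
Let $\varphi(t)=\E[e^{2\pi\ii tX}]$. Then $Q(X)=O(\int_0^1|\varphi|)$. If $\varphi\ge0$, then $Q(X)=\Theta(\int_0^1\varphi)$.
\end{fact}

In particular, $c(u)=\Theta(Q(u\cdot\dot x))$, where $\dot x=(x-x')/2$ for independent uniform $x,x'$.

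\begin{fact}[Kesten \cite{Kesten}]\label{fact:kesten}
If $X_1,\dots,X_t$ are independent and $Q(X_j)\le r\le1/2$ for all $j$, then $Q(X_1+\dots+X_t)=O(r/\sqrt t)$.
\end{fact}

\begin{fact}[Hanson--Wright inequality, see \cite{RV}]\label{fact:hw}
If $P$ is an orthogonal projection of rank $d$ in $\R^n$ and $x$ is uniform in $\bn$, then $\Pr[\|Px\|^2\le d/2]\le2e^{-\Omega(d)}$.
\end{fact}

\subsection{Sparse convolution.}

\begin{lemma}\label{lem:conv}
Let $A,A'\subseteq[-N,N]$ be nonempty sets of integers and let $t=|A+A'|$. Let $F,F',G$ be integer sequences supported on $A$, $A'$ and $A+A'$, with entries at most $\Delta$ in absolute value. In deterministic time $t\cdot\polylog(N\Delta)$ one can compute the set $A+A'$, the convolution $F*F'$, and the sums $\sum_{k'}F'(k')G(k+k')$ for all $k\in A$.
\end{lemma}

\begin{proof}
Bringmann, Fischer and Nakos \cite[Theorem~1]{BFN} convolve nonnegative integer sequences in deterministic time $\polylog(N\Delta)$ per nonzero output entry. Apply this to the indicators of $A,A'$ and to the positive and negative parts of $F,F'$.

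For the last task we transpose their algorithm. By Chinese remaindering it suffices to work modulo polylogarithmically many small primes $p$. As in \cite[Section~3]{BFN}, construct in time $\polylog(N\Delta)$ a field of characteristic $p$ with an element $\omega$ of order greater than $4N$. Interpolate a polynomial $\sum_{j<t}R_jX^j$ that takes the value $G(k)$ at $\omega^k$ for each $k\in A+A'$. Then for $k\in A$,
\[
\sum_{k'}F'(k')G(k+k')=\sum_{j<t}R_j\Big(\sum_{k'}F'(k')\omega^{jk'}\Big)\omega^{jk}.
\]
This takes one interpolation, one transposed Vandermonde product and one multipoint evaluation. Each costs $t\cdot\polylog(t)$ field operations.
\end{proof}

\section{Proof of Theorem~\ref{thm:range}}\label{sec:range}

\subsection{Informal overview.}

We represent each subset sum by its cheapest expression as a nonnegative integer combination of the weights. These representations are irreducible in the sense of Gomory \cite{Gomory}: distinct vectors below one of them have distinct sums. A large collision probability then limits the size of their entries. It also limits the number of their supports, by the symmetrization of shifted Gaussian sums familiar from lattice theory \cite{Ban}. For real weights, we round at the finest scale on which they lie close to a lattice.

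\subsection{Integer weights.}

We may assume that no $a_i$ is zero. The values of $a\cdot x$ are in bijection with the set $R=\{a\cdot\sigma:\sigma\in\{0,1\}^n\}$. Write $c=c(a)$. Let $t\in[0,1]$ be random with density $c^{-1}\prod_i\cos^2(\pi a_it)$, and put
\[
v_i=-\E_t[\ln\cos^2(\pi a_it)]\in(0,\infty),\qquad V=\sum_iv_i .
\]
For every $m\in\Z_{\ge0}^n$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int_0^1\prod_i\cos^{2m_i}(\pi a_it)\,dt
=c\,\E_t\Big[\prod_i\cos^{2(m_i-1)}(\pi a_it)\Big]\ \ge\ c\,e^{V-v\cdot m}.
\end{equation}

Order the vectors $\nu\in\Z_{\ge0}^n$ by their cost $v\cdot\nu$, breaking ties lexicographically. Let $\mathcal N$ be the set of $\nu$ that come first among all vectors with the same value of $a\cdot\nu$. The map $\nu\mapsto a\cdot\nu$ is injective on $\mathcal N$. Moreover $\mathcal N$ is closed downwards. Indeed, if $\nu'\le\nu$ coordinatewise and $\nu''$ precedes $\nu'$ with the same sum, then $\nu-\nu'+\nu''$ precedes $\nu$ with the same sum.

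\medskip\noindent\emph{Entries.}
Fix $\nu\in\mathcal N$. No nonzero $z\in\Z^n$ with all $|z_i|\le\nu_i$ has $a\cdot z=0$, since $z_+$ and $z_-$ would be distinct members of $\mathcal N$ with equal sums. The function $\cos^{2j}(\pi s)$ has frequencies $-j,\dots,j$ and constant term $p_j=\binom{2j}{j}4^{-j}$. So for $m=\nu$ only the product of the constant terms contributes to the integral in \eqref{eq:jensen}. Hence
\begin{equation}\label{eq:entries}
\prod_ip_{\nu_i}\ge c\,e^{V-v\cdot\nu}.
\end{equation}

\noindent\emph{Supports.}
Let $\zeta\in\Z^n$ be random with $\Pr[\zeta=z]$ proportional to $e^{-\|z\|^2/2}$. Let $\sigma\in\{0,1\}^n$ have $|\sigma|$ ones. Pairing $z$ with $-z$ gives
\[
\Pr[a\cdot\zeta=a\cdot\sigma]=e^{-|\sigma|/2}\sum_{z:\,a\cdot z=0}\Pr[\zeta=z]\cosh(z\cdot\sigma)\ \ge\ e^{-|\sigma|/2}\Pr[a\cdot\zeta=0].
\]
By Poisson summation and the same pairing, for $|s|\le1/2$ we have
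\[
\E[e^{2\pi\ii s\zeta_1}]=\frac{\sum_{l\in\Z}e^{-2\pi^2(l+s)^2}}{\sum_{l\in\Z}e^{-2\pi^2l^2}}\ \ge\ e^{-2\pi^2s^2}\ \ge\ \cos^4(\pi s).
\]
The two ends of this chain have period one. Fourier inversion and \eqref{eq:jensen} with all $m_i=2$ therefore give $\Pr[a\cdot\zeta=0]\ge ce^{-V}$. The sums $a\cdot\sigma$ are distinct for $\sigma\in\mathcal N$, so
\begin{equation}\label{eq:supports}
\sum_{\sigma\in\mathcal N\cap\{0,1\}^n}e^{-|\sigma|/2}\le e^V/c .
\end{equation}

\noindent\emph{Counting.}
The sequence $(j+1/4)p_j^2$ increases to $1/\pi$. By convexity of $s^{-11/8}$,
\[
\sum_{j\ge1}p_j^{11/4}\le2^{-11/4}+\pi^{-11/8}\int_{7/4}^\infty s^{-11/8}\,ds<0.15+0.45<e^{-1/2}.
\]
The indicator of the support of any $\nu\in\mathcal N$ lies in $\mathcal N$, and $p_0=1$. Grouping by supports and using \eqref{eq:supports}, we get
\[
\sum_{\nu\in\mathcal N}\prod_ip_{\nu_i}^{11/4}\le e^V/c.
\]
For $s\in R$ let $\nu(s)\in\mathcal N$ be the vector with sum $s$. The map $s\mapsto\bar s=\sum_ia_i-s$ permutes $R$. Comparing with a subset and its complement shows that $v\cdot\nu(s)+v\cdot\nu(\bar s)\le V$. Thus the average of $v\cdot\nu(s)$ over $R$ is at most $V/2$. By \eqref{eq:entries} and convexity, the left side of the last display is at least $|R|\,c^{11/4}e^{11V/8}$. Therefore $|R|\le c^{-15/4}$, which is (i).

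\subsection{Real weights.}

Let $\xi$ be the largest number in $(0,1]$ for which $\xi u$ is within Euclidean distance $\sqrt b$ of $\Z^n$. Write $\xi u=a+r$ with $a\in\Z^n$ and $\|r\|^2\le b$. By Hoeffding's bound, each of $|r\cdot x|$ and $|r\cdot\dot x|$ exceeds $2b$ with probability at most $2e^{-2b}$.

We have $\cos^2(\pi s)\le e^{-s^2}$ for $|s|\le1/2$. So the integrand defining $c(u)$ is at most $e^{-b}$ on $(\xi,1]$, and
\[
c(u)\le\xi\,c(\xi u)+e^{-b}.
\]
Every point probability of $a\cdot\dot x$ is at most $c(a)$, so $Q(\xi u\cdot\dot x)\le(4b+2)c(a)+2e^{-2b}$. Fact~\ref{fact:esseen} now gives $c(u)=O(b\xi\,c(a)+e^{-b})$. Since $c(u)\ge e^{-b/2}$ and $b$ is large, $1/c(a)=O(b\xi/c(u))$.

Suppose that $\Pr[|u\cdot x-k|\le b]\ge e^{-b}$. Then some $x$ satisfies both $|u\cdot x-k|\le b$ and $|r\cdot x|\le2b$, so $k$ is within $3b/\xi$ of $(a\cdot x)/\xi$. By (i), the number of such $k$ is at most
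\[
(7b/\xi)\,c(a)^{-\gamma}=O\big(b^{\gamma+1}\xi^{\gamma-1}c(u)^{-\gamma}\big).
\]
As $\xi\le1$, this proves (ii). \qed

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

\subsection{Overview and notation.}

Rounding the weights to a grid would add noise that grows like $\sqrt n$. Instead we spread each weight over nearby grid points with a smooth kernel, as in nonuniform fast Fourier transforms \cite{DR}. Our kernel is signed, and it barely widens when convolved with itself $n$ times. We split the variables into two parts, as in \cite{HS}, and convolve along a binary tree on each part, discarding tiny entries. Theorem~\ref{thm:range} bounds the number of entries that survive. A pass back down the trees, in the manner of \cite{BS}, then yields all the Chow parameters together.

Assume that $n\ge2$ and that $B$ exceeds a large constant. Put
\[
J=B^3,\qquad H=16J^2,\qquad N=2^{4B},\qquad u=Jw,\qquad S_I=\sum_{i\in I}u_ix_i .
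\]
Then $|S_I|+3H\le N/4$ always. Call a quantity \emph{negligible} if its absolute value is at most $2^{-J+O(B^2)}$. It suffices to compute each $\widehat g(i)$ with negligible error.

\subsection{Moving to a grid.}

For nonempty $I\subseteq[n]$ and $i\in I\cup\{0\}$, define the real sequence $F_{I,i}\in\ell_2(\Z)$ by
\[
\sum_kF_{I,i}(k)e^{\ii k\xi}=e^{-|I|\xi^{2J}}\,\E[x_ie^{\ii\xi S_I}]\qquad(|\xi|<\pi),
\]
and write $F_I=F_{I,0}$. The right side has modulus at most one. So $\|F_{I,i}\|\le1$, and convolution with $F_{I,i}$ does not increase $\ell_2$ norms. By independence,
\begin{equation}\label{eq:product}
F_{I'\cup I'',i}=F_{I',i}*F_{I''}\qquad\text{for disjoint $I',I''$ and $i\in I'\cup\{0\}$.}
\end{equation}

\begin{lemma}\label{lem:grid}
Let $\psi_m(s)=\frac1{2\pi}\int_\R e^{-m\xi^{2J}}e^{\ii s\xi}\,d\xi$ and $\phi_y(s)=e^{-(s-y)^2/(2J^2)}$.
\begin{enumerate}
\item[(a)] $|\psi_m(s)|\le e^{-|s|/(8J)}$ for $1\le m\le n$.
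\item[(b)] $F_{I,i}$ is within $2^{-J}$ in $\ell_2$ of the sequence $k\mapsto\E[x_i\psi_{|I|}(S_I-k)]$.
\item[(c)] $\sum_kF_{I,i}(k)\phi_y(k)-\E[x_i\phi_y(S_I)]$ is negligible for every $y\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Move the contour to the line $\mathrm{Im}\,\xi=\sign(s)/(8J)$, on which $|e^{\ii s\xi}|=e^{-|s|/(8J)}$. If $|\mathrm{Re}\,\xi|\le1/4$, then $|e^{-m\xi^{2J}}|\le e^{n4^{-J}}\le2$. Otherwise $\xi^{2J}$ has argument in $[-1,1]$, so $|e^{-m\xi^{2J}}|\le e^{-(\mathrm{Re}\,\xi)^{2J}/2}$. These bounds hold throughout the strip, which justifies the move. On the new line they integrate to less than $2\pi$.

(b) The difference comes from the range $|\xi|>\pi$ in the integral defining $\psi_{|I|}$. By Parseval's identity, the interval $[2\pi l-\pi,2\pi l+\pi]$ contributes a sequence of norm at most $e^{-(\pi l)^{2J}}$. Sum over $l\neq0$.

(c) Write $\phi_y(s)=\E_Z[e^{\ii(s-y)Z/J}]$. This bounds the difference by the expected distance, at $\xi=Z/J$, between the Fourier series of $F_{I,i}$ and $\E[x_ie^{\ii\xi S_I}]$. That distance is at most $n4^{-J}$ for $|\xi|\le1/2$, and at most $2$ in any case. Finally, $\Pr[|Z|>J/2]$ is negligible.
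\end{proof}

\subsection{The two passes.}

Fix $1\le j<n$; we choose it in Section~\ref{sec:cost}. Form a tree whose root $[n]$ has children $\{1,\dots,j\}$ and $\{j+1,\dots,n\}$, with a balanced binary tree below each child. The leaves are singletons. We denote the children of a node $I$ by $I',I''$.

\medskip\noindent{\bf The upward pass.}
Let $e_h=N^{2h+1}2^{-J}$, which is negligible for $h\le B$. For every node $I$ other than the root, of height $h$ say, we compute a sequence $\tilde F_I$ such that
\begin{equation}\label{eq:up}
\|\tilde F_I-F_I\|\le e_h,\qquad\text{and}\qquad\Pr[|S_I-k|\le H]\ge2^{-J}\ \text{ whenever }\tilde F_I(k)\ne0 .
\end{equation}
Such a sequence has at most $N$ nonzero entries, so $\|\tilde F_I\|_1\le2\sqrt N$.

At a leaf, use the expression in Lemma~\ref{lem:grid}(b), with $\psi_1$ computed to $2J$ bits on $[-H,H]$ and replaced by zero elsewhere. This satisfies \eqref{eq:up}, and it approximates $F_{\{i\},i}$ equally well. Each value of $\psi_1$ takes time $\poly(B)$: cut off the integral where $\xi^{2J}=\Theta(J)$ and integrate a Taylor polynomial.

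At a node of height $h+1$, compute $\tilde F_{I'}*\tilde F_{I''}$ exactly. By \eqref{eq:product}, its distance from $F_I$ is at most $(2\sqrt N+1)e_h\le Ne_h/2$. Obtain $\tilde F_I$ by rounding each entry towards zero to a multiple of $Ne_h$. The total error is at most $Ne_h/2+N^{3/2}e_h\le e_{h+1}$. If an entry $k$ survives, then Lemma~\ref{lem:grid}(a,b) gives
\[
3\cdot2^{-J}\le Ne_h/2\le|F_I(k)|\le\Pr[|S_I-k|\le H]+e^{-2J}+2^{-J}.
\]
So \eqref{eq:up} holds.

Let $A_I$ be the set of integers within $2H$ of the support of $\tilde F_I$. At each node other than the root, the upward pass also computes $A_I$ and, if the node is not a leaf, $A_{I'}+A_{I''}$.

\begin{lemma}\label{lem:outside}
For every node $I$ other than the root and every $i\in I\cup\{0\}$, the restriction of $F_{I,i}$ to $\Z\setminus A_I$ has negligible norm.
\end{lemma}

\begin{proof}
Let $y$ be an integer at distance at least $H-1$ from the support of $\tilde F_I$. Then $\sum_k\tilde F_I(k)\phi_y(k)$ is negligible. By \eqref{eq:up} and Lemma~\ref{lem:grid}(c), so is $\E[\phi_y(S_I)]$, and hence so is $\Pr[|S_I-y|\le1]$. Sum over such $y$ in $[-N,N]$. It follows that, except with negligible probability, $S_I$ lies within $H$ of the support of $\tilde F_I$. Thus $\sum_{k\notin A_I}\E[e^{-|S_I-k|/(8J)}]$ is negligible. Now apply Lemma~\ref{lem:grid}(a,b).
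\end{proof}

\noindent{\bf The downward pass.}
For every node $I$ we define a finitely supported sequence $G_I$ such that
\begin{equation}\label{eq:down}
\langle G_I,F_{I,i}\rangle-\widehat g(i)\ \text{ is negligible for all }i\in I\cup\{0\}.
\end{equation}
At the leaves this gives all the Chow parameters.

For the root, let
\[
\Gamma(s)=\frac1{J\sqrt{2\pi}}\int_{-N}^N\sign(y-Jt)\,\phi_y(s)\,dy .
\]
For $|s|\le N/2$ this differs negligibly from $\E_Z[\sign(s/J-t+Z)]$. By Lemma~\ref{lem:grid}(c), $\langle\Gamma,F_{[n],i}\rangle$ differs negligibly from $\widehat g(i)$. For $|k|\le N/2$, let $G_{[n]}(k)$ be $\E_Z[\sign(k/J-t+Z)]$ computed to $J$ bits if $|k-Jt|\le H$, and let it be $\sign(k-Jt)$ otherwise. For $|k|>N/2$ let it be zero. By Lemma~\ref{lem:grid}(a,b), $F_{[n],i}$ has negligible norm on $|k|>N/2$, so \eqref{eq:down} holds. This sequence is represented implicitly.

For a child $I'$ of $I$ with sibling $I''$, put
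\begin{equation}\label{eq:message}
G_{I'}(k)=\one[k\in A_{I'}]\sum_{k'}\tilde F_{I''}(k')\,G_I(k+k').
\end{equation}
Norms grow by a factor of at most $2\sqrt N$ per level, so every $\|G_I\|$ is at most $2^{O(B^2)}$. We have
\[
\langle G_{I'},F_{I',i}\rangle=\big\langle G_I,\ \tilde F_{I''}*(\one_{A_{I'}}F_{I',i})\big\rangle .
\]
By \eqref{eq:product}, the second argument on the right differs from $F_{I,i}$ by
\[
(\tilde F_{I''}-F_{I''})*F_{I',i}-\tilde F_{I''}*(\one_{\Z\setminus A_{I'}}F_{I',i}).
\]
This has negligible norm by \eqref{eq:up} and Lemma~\ref{lem:outside}. Adding the errors over at most $B+1$ levels proves \eqref{eq:down}.

\subsection{Running time.}\label{sec:cost}

All numbers have $\poly(B)$ bits, since \eqref{eq:message} adds only $O(J)$ bits per level. By Lemma~\ref{lem:conv}, an internal node $I$ other than the root costs $(|A_I|+|A_{I'}+A_{I''}|)\poly(B)$ in each pass. The sequence $G_{[n]}$ consists of $O(H)$ constant pieces. So at the root, each value in \eqref{eq:message} is obtained in time $\poly(B)$ from the prefix sums of $\tilde F_{I''}$. In particular, the downward pass takes at most $\poly(B)$ times as long as the upward pass.

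Let $q_I=Q(\sum_{i\in I}u_i\dot x_i)\ge1/N$. By \eqref{eq:up} and independence, every $k$ in $A_I$ or in $A_{I'}+A_{I''}$ satisfies $\Pr[|S_I-k|\le6H]\ge4^{-J}$. Apply Theorem~\ref{thm:range}(ii) with $b=6H$, together with Fact~\ref{fact:esseen}. It follows that node $I$ costs $q_I^{-\gamma}\poly(B)$.

Consider one level of the tree on a part $I_0$ with $q_{I_0}\ge q/2$. Its nodes are disjoint subsets of $I_0$, so they all have $q_I\ge q/2$. For $r\le1/2$, Fact~\ref{fact:kesten} shows that at most $O(r^2/q^2)$ of them have $q_I\le r$. The nodes with $r/2<q_I\le r$ thus contribute $O(r^{2-\gamma}q^{-2})=O(q^{-\gamma})$ to $\sum_Iq_I^{-\gamma}$. There are $O(B)$ dyadic values of $r$, and the nodes with $q_I>1/2$ contribute $O(n)$. So the upward pass on $I_0$ takes time at most
\begin{equation}\label{eq:time}
(n+q^{-\gamma})\poly(B).
\end{equation}

It remains to choose $j$. By Fact~\ref{fact:esseen} and the Cauchy--Schwarz inequality, there is a constant $C\ge2$ such that for every $I$,
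\[
Q(S_{[n]})\le Q(S_{[n]}/2)=O\Big(\int_0^1\prod_i|\cos(\pi u_is)|\,ds\Big)\le C\sqrt{q_I\,q_{[n]\setminus I}} .
\]
Put $q=Q(S_{[n]})/C\ge Q(w\cdot x)/(CJ)$. Adding one index to $I$ at most halves $q_I$, because $\Pr[\dot x_i=0]=1/2$. In particular, singletons have $q_I\ge1/2\ge q$. Let $j^*$ be the largest $j<n$ with $q_{[j]}\ge q$. Either the complement of $[j^*]$ is a singleton, or $q_{[j^*+1]}<q$ and hence $q_{[n]\setminus[j^*+1]}>q$. In both cases $q_{[n]\setminus[j^*]}\ge q/2$. Thus \eqref{eq:time} applies to the first part whenever $j\le j^*$, and to the second part whenever $j\ge j^*$.

The algorithm tries the time budgets $1,2,4,\dots$, and for each it runs a binary search on $j$. If the upward pass on the first part overruns the budget, it decreases $j$. Otherwise, if the pass on the second part overruns, it increases $j$. If both passes finish, it proceeds to the downward pass. Once the budget reaches \eqref{eq:time}, the search never discards $j^*$, so it succeeds. This proves Theorem~\ref{thm:count}. \qed

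\section{The Algorithm and its Analysis}\label{sec:alg}

\subsection{Algorithm and proof overview.}

We first remove the threshold. Let $x_0$ be a uniform bit as well, and replace $f$ by the odd function $x_0f(x_0x)$. Its $n+1$ degree-one coefficients are the Chow parameters of $f$. A bounded function $G(x_0,x)$ corresponds to $g(x)=(G(1,x)-G(-1,-x))/2$, whose Chow parameters are the degree-one coefficients of $G$. The distance from $f$ is preserved too, since $\dist(f,g)=1-\E[fg]$ for bounded $g$. So robustness carries over. In this section we rename $n+1$ as $n$ and write $\chi_g=\E[g(x)x]\in\R^n$.

The analysis uses two losses:
\begin{align*}
L(z)&=2\E[(1-f(x)\,z\cdot x)_+]+6\kappa\|z\|,\\
\Psi(y)&=2\E[(f(x)\,y\cdot x)_-]+6\kappa\|y\|=\E|y\cdot x|-y\cdot\chi_f+6\kappa\|y\| .
\end{align*}
Note that $\Psi\le L$, and that $\Psi$ is positively homogeneous, subadditive and $3$-Lipschitz. We want a vector with small hinge loss $L$, but the Chow parameters give access only to $\Psi$.

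A vector $y$ with small $\Psi(y)$ rarely has the wrong sign by a large margin, yet $y\cdot x$ may be close to zero on much of the cube. Now suppose that we have several such vectors, and that together they are long in about $\Lambda$ orthogonal directions. By Fact~\ref{fact:hw}, they are almost never all close to zero at the same point. They rarely cancel, because their signs agree with $f$. So a multiple of their sum has small hinge loss. The algorithm finds these vectors one at a time, each in a metric that makes the earlier ones short.

\subsection{A separation routine.}

\begin{lemma}\label{lem:margin}
There is a vector $w^*$ with $\|w^*\|\le\eta/\kappa$ and $2\E[(1-f(x)\,w^*\cdot x)_+]\le\eta$.
\end{lemma}

\begin{proof}
Let $g$ be bounded and let $\Delta=\|\chi_f-\chi_g\|$. Then $\dist(f,g)\le\eta+\eta\Delta/\kappa$. This is immediate if $\Delta\le\kappa$, and otherwise it follows from robustness applied to $f+(\kappa/\Delta)(g-f)$. Take $g=f(1-h)$, where $h:\bn\to[0,2]$. The inequality becomes
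\[
\min_{\|w\|\le\eta/\kappa}\E[h(x)(1-f(x)\,w\cdot x)]\le\eta .
\]
By the minimax theorem a single $w^*$ works for all $h$. Maximizing over $h$ gives the lemma.
\end{proof}

\begin{lemma}\label{lem:sep}
There is a deterministic routine {\tt Separate} that, given $w$ with $1\le\|w\|\le2^{O(\Lambda)}$, either \emph{halts} with a vector $z$ such that $L(z)\le800\eta$, or returns a vector $a$ of $O(\log(n/\kappa))$-bit numbers such that
\begin{enumerate}
\item[(S1)] $a\cdot y\le\Psi(y)$ for all $y$;
\item[(S2)] $\Psi(w)\le6(a\cdot w)_++9\eta$;
\item[(S3)] $a\cdot w^*\le0$.
\end{enumerate}
It makes $O(\Lambda)$ calls to {\tt SmoothChow}, each on a linear form with $Q\ge\eta/\Lambda$.
\end{lemma}

\begin{proof}
For $z\in\R^n$ let $Y=z\cdot x+Z/\Lambda$, and define
\[
g_z(x)=\E_Z\big[\sign(Y)\one[|Y|>1]\big],\qquad\beta(z)=\Pr[|Y|\le1],\qquad\gap(z,g)=\E|z\cdot x|-z\cdot\chi_g .
\]
The functions $\sign(Y)\one[|Y|>1]$ and $\one[|Y|\le1]$ equal $\frac12(\sign(Y+1)\pm\sign(Y-1))$ almost surely. So two calls to {\tt SmoothChow}, with weights $\Lambda z$ and thresholds $\pm\Lambda$, compute $\chi_{g_z}$ and $\beta(z)$. We have
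\begin{equation}\label{eq:smooth}
\dist(f,g_z)\ge\beta(z),\qquad\Pr[|z\cdot x|\le1]\le3\beta(z),\qquad\gap(z,g_z)\le2\beta(z)+\eta .
\end{equation}
The first bound holds because $1-|g_z(x)|\ge\Pr_Z[|Y|\le1]$, and the second because $\Pr[0\le Z\le\Lambda]\ge1/3$. For the third, consider $|z\cdot x|-(z\cdot x)\sign(Y)\one[|Y|>1]$. If $|Z|\le\Lambda$, it is at most $2\cdot\one[|Y|\le1]$. If $|Z|>\Lambda$, it vanishes unless $|z\cdot x|\le2|Z|/\Lambda$, so it is at most $4|Z|/\Lambda$. The latter case contributes at most $2^{-\Lambda}\le\eta$ to the expectation.

\medskip\noindent\emph{The routine.}
Let $z_j=2^jw$, and let $j_0$ be the largest integer with $\|z_{j_0}\|\le1/2$. For $j=j_0,j_0+1,\dots,\Lambda$ compute an estimate $\tilde\beta_j$ of $\beta(z_j)$ to within $\pm\eta$. Stop as soon as $\tilde\beta_j\le8\eta$. We do not stop at $j_0$, because $\beta(z_{j_0})\ge1/4$ by Chebyshev's inequality and \eqref{eq:smooth}. For every $j$ examined, $\beta(z_j)$ or $\beta(z_{j-1})$ is therefore at least $7\eta$. So $\Lambda z_j\cdot x$ falls in some interval of length $4\Lambda$ with probability at least $7\eta$, which gives $Q\ge\eta/\Lambda$.

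\emph{Case I: we never stop early.} Let $g=g_{z_\Lambda}$. Then $\dist(f,g)\ge7\eta$ and $\gap(w,g)\le3\cdot2^{-\Lambda}\le3\eta$.

\emph{Case II: we stop at $j$ with $\tilde\beta_j\le8\eta$.} Let $\lambda=8\eta/\tilde\beta_{j-1}<1$ and $g=\lambda g_{z_{j-1}}+(1-\lambda)g_{z_j}$. Here $7\eta\le\lambda\beta(z_{j-1})\le9\eta$ and $\beta(z_j)\le9\eta$. Both $\dist(f,g)$ and $\gap(z,g)$ are affine in $g$, so \eqref{eq:smooth} gives $\dist(f,g)\ge7\eta$ and
\[
\gap(z_j,g)\le2\lambda(2\beta(z_{j-1})+\eta)+2\beta(z_j)+\eta\le60\eta .
\]

In either case compute a vector $a$ within distance $\kappa$ of $\chi_g-\alpha+4\kappa w/\|w\|$. If we are in Case~II and $a\cdot z_j\le60\eta$, halt with $z_j$. Otherwise return $a$.

\medskip\noindent\emph{Correctness.}
We have $a=\chi_g-\chi_f+4\kappa w/\|w\|+e$ with $\|e\|\le2\kappa$. This gives (S1), since $y\cdot\chi_g\le\E|y\cdot x|$. With $h=|f-g|\le2$, Lemma~\ref{lem:margin} gives
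\[
a\cdot w^*\le-\E[h]+\E[h(x)(1-f(x)\,w^*\cdot x)]+6\kappa\|w^*\|\le-7\eta+\eta+6\eta=0,
\]
which is (S3). Every positive multiple $z$ of $w$ satisfies $a\cdot z\ge z\cdot(\chi_g-\chi_f)+2\kappa\|z\|$, and hence
\begin{equation}\label{eq:psi}
\Psi(z)\le3\,a\cdot z+3\,\gap(z,g).
\end{equation}
In Case~I this gives (S2). In Case~II, if we do not halt, it gives $\Psi(z_j)\le6\,a\cdot z_j$, and (S2) follows by homogeneity. If we halt, it gives $\Psi(z_j)\le360\eta$. Since $(1-s)_+\le2s_-+\one[|s|\le1]$, we then have $L(z_j)\le2\Psi(z_j)+6\beta(z_j)\le800\eta$.
\end{proof}

\subsection{Halving the loss.}

By Fact~\ref{fact:hw}, there is $d=O(\Lambda)$ such that $\Pr[\|Px\|<1]\le\kappa$ for all orthogonal projections $P$ of rank $d$. Let $k=C\Lambda^2$ for a large integer constant $C$, and let $M$ be the power of two in $[160k,320k)$. We take $C$ large enough that
\begin{equation}\label{eq:k}
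2^k>4M^2(50k/\kappa^2)^d .
\end{equation}
Put $\mu=1/(8M^2)$. For a positive definite matrix $T$, write $\|y\|_T=\sqrt{y^\top Ty}$.

\medskip\noindent{\bf Procedure} {\tt Halve}$(z,\theta)$. Start a list with $y_1=z$. While the list has fewer than $k$ vectors, perform the following \emph{round}, in which sums run over the current list.
\begin{enumerate}
\item Set $T=I+\sum_jy_jy_j^\top$, \ $m=z+\frac1M\sum_jy_j$ \ and \ $p=\alpha$.
\item Let $w=m+\lambda Tp$, where $\lambda$ is the power of two with $4M\le\lambda\|p\|_T<8M$. Run {\tt Separate} on $w$. If it halts, halt with its output. Otherwise let $a$ be the vector returned.
\item If $a\cdot w>3\theta$, replace $p$ by $p-ta$ and go back to Step~2. Here $t$ is the power of two with $\mu/2<t\|a\|_T/\|p\|_T\le\mu$.
\item Otherwise round $w$ to a vector $y$ of $O(\log(n/\kappa))$-bit numbers with $\|y-w\|\le\kappa$, and append $y$ to the list.
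\end{enumerate}
When the list is full, return $z'=\frac1M\sum_{j=1}^ky_j$.

\begin{lemma}\label{lem:halve}
Let $800\eta\le\theta\le2$ and $L(z)\le\theta$. After $O(\Lambda^{11})$ calls to {\tt Separate}, the procedure either halts with a vector whose loss $L$ is at most $800\eta$, or returns $z'$ with $L(z')\le\theta/2$.
\end{lemma}

\begin{proof}
\emph{The listed vectors have small loss and are long.}
By (S2), a vector appended in Step~4 has $\Psi(y)\le18\theta+9\eta+3\kappa$. Also $\Psi(z)\le\theta$. So throughout,
\begin{equation}\label{eq:list}
\Psi(y_j)\le20\theta,\qquad\|y_j\|\le7/\kappa,\qquad I\preceq T\preceq(50k/\kappa^2)I .
\end{equation}
Every vector already in the list has $\|y_j\|_{T^{-1}}\le1$, so $\|m\|_{T^{-1}}\le2$. As $\|Tp\|_{T^{-1}}=\|p\|_T$, every query satisfies
\[
4M-2\le\|w\|_{T^{-1}}\le8M+2 .
\]
By \eqref{eq:list}, each query is thus a legal input to {\tt Separate}. Moreover, appending $y$ multiplies $\det T$ by $1+\|y\|_{T^{-1}}^2\ge4M^2$.

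\medskip\noindent\emph{Each round is short.}
Let $\|e\|\le1/M$. Since $(s+s')_-\le(1-s)_++(|s'|-1)_+$ and $M\ge\Lambda$, Hoeffding's bound gives
\[
\Psi(z+e)\le L(z)+4\int_1^\infty\exp(-M^2s^2/2)\,ds+6\kappa/M\le\theta+2\kappa\le2\theta .
\]
Apply (S1) to $z+e$ with $e$ in the direction of $a$. This gives $a\cdot z+\|a\|/M\le2\theta$. By (S1) and \eqref{eq:list}, we also have $a\cdot y_j+|a\cdot y_j|\le40\theta$. Since $\|a\|_T\le\|a\|+\sum_j|a\cdot y_j|$, we conclude that
\[
a\cdot m+\|a\|_T/M\le2\theta+40k\theta/M\le3\theta .
\]
So whenever Step~3 makes an update, $\lambda\,a^\top Tp>\|a\|_T/M$, and therefore $a^\top Tp>\mu\|a\|_T\|p\|_T$. With $s=t\|a\|_T/\|p\|_T\in(\mu/2,\mu]$, we obtain
\[
\|p-ta\|_T^2\le(1-2s\mu+s^2)\|p\|_T^2\le(1-\mu^2/2)\|p\|_T^2 .
\]
On the other hand, $p\cdot w^*$ never decreases, by (S3). Its initial value is
\[
\alpha\cdot w^*\ge\chi_f\cdot w^*-\eta\ge1-3\eta/2\ge1/2,
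\]
by Lemma~\ref{lem:margin}. Hence $\|p\|_T\ge\|p\|\ge1/(2\|w^*\|)\ge\kappa$ at all times. Initially $\|p\|_T^2\le200k/\kappa^2$, because $\|\alpha\|\le2$. A round therefore makes $O(\mu^{-2}\Lambda)=O(\Lambda^9)$ calls, and there are fewer than $k=O(\Lambda^2)$ rounds.

\medskip\noindent\emph{A full list halves the loss.}
Suppose that the list is filled, and let $S=\sum_{j=1}^ky_jy_j^\top$. Then $S$ has rank at most $k$, and $\det(I+S)\ge(4M^2)^{k-1}$. If fewer than $d$ eigenvalues of $S$ were at least $M^2$, then \eqref{eq:list} would give
\[
(4M^2)^{k-1}\le\det(I+S)\le(2M^2)^k(50k/\kappa^2)^d,
\]
contradicting \eqref{eq:k}. So $S\succeq M^2P$ for an orthogonal projection $P$ of rank $d$. It follows that $\sum_j|y_j\cdot x|\ge M\|Px\|$ for every $x$. Since
\[
f(x)\,z'\cdot x=\frac1M\sum_j|y_j\cdot x|-\frac2M\sum_j(f(x)\,y_j\cdot x)_-,
\]
we get
\[
(1-f(x)\,z'\cdot x)_+\le\one[\|Px\|<1]+\frac2M\sum_j(f(x)\,y_j\cdot x)_- .
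\]
Take expectations, and bound $\|z'\|$ by the triangle inequality. The result is
\[
L(z')\le2\kappa+\frac2M\sum_j\Psi(y_j)\le2\kappa+\theta/4\le\theta/2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}.}

Start with $z=0$ and $\theta=L(0)=2$. While $\theta>800\eta$, replace $z$ by {\tt Halve}$(z,\theta)$ and $\theta$ by $\theta/2$, stopping at once if the procedure halts. By Lemma~\ref{lem:halve}, we obtain a vector $z$ with $L(z)\le800\eta$ after $O(\Lambda^{12})$ calls to {\tt Separate}.

Let $K$ be an integer with $K^2\ge2n\ln(2/\eta)$ and $K=O(\sqrt{n\ln(2/\eta)})$. Output the integer vector $v$ nearest to $Kz$. By Markov's inequality, $\Pr[f(x)\,z\cdot x\le1/2]\le L(z)$. By Hoeffding's bound, $\Pr[|(v-Kz)\cdot x|\ge K/2]\le\eta$. So
\[
\Pr[f(x)\,v\cdot x\le0]\le801\eta .
\]
This event is invariant under $x\mapsto-x$, so it has the same probability when the added bit is fixed to $1$. Since $\|z\|\le L(z)/(6\kappa)$, we have $\|v\|=O(K\eta/\kappa+\sqrt n)=O(\sqrt n/\kappa)$.

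We turn to the running time. The vectors $a$, and the vectors $y_j$ with $j\ge2$, have $O(\log(n/\kappa))$-bit entries. The entries of $z$ gain $O(\log M)$ bits in each call to {\tt Halve}. The multipliers $\lambda$ and $t$ are powers of two whose exponents are $O(\log(n/\kappa))$ in absolute value, and they are found by comparing squared norms. Hence {\tt Halve} runs in exact arithmetic on numbers of $\polylog(n/\kappa)$ bits. The matrix $T$ is never formed: a product $Tp$ is computed from the list in $O(nk)$ operations. Each of the $O(\Lambda^{13})$ calls to {\tt SmoothChow} has $B=\polylog(n/\kappa)$ and $Q\ge\eta/\Lambda$. Theorem~\ref{thm:count} now gives the stated bound. \qed

\section{The Main Results}\label{sec:main}

We use the robust form of Chow's theorem.

\begin{theorem}[{\cite[Theorem~7]{DDFS}}]\label{thm:ddfs}
There is a constant $C$ such that, for every $0<\eta\le2^{-10}$, every LTF is $(\eta,2^{-C\log^3(1/\eta)})$-robust.
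\end{theorem}

Here is the formal version of Theorem~\ref{thm:main}.

\begin{theorem}[Main]\label{thm:formal}
There is a function $\kappa(\eps)=2^{-O(\log^3(1/\eps))}$ for which the following holds. Let $f$ be an LTF on $\bn$, let $0<\eps<1/2$, and let $\alpha$ be given in binary with $\|\alpha-\chi_f\|\le\kappa(\eps)$. From $\alpha$ and $\eps$, a deterministic algorithm computes an LTF $f^*$ with $\Pr[f\ne f^*]\le\eps$ in time
\[
(n+\eps^{-15/4})\cdot\polylog(n/\eps).
\]
The weights of $f^*$ form an integer vector of norm $O(\sqrt n/\kappa(\eps))$. The same guarantee is achievable on a deterministic PRAM in time $\polylog(n/\eps)$ with work $(n+\eps^{-15/2})\cdot\polylog(n/\eps)$.
\end{theorem}

\begin{proof}
Let $\eta$ be the largest power of two that is at most $2^{-10}\eps$. By Theorem~\ref{thm:ddfs}, there is a power of two $\kappa=2^{-O(\log^3(1/\eps))}\le\eta$ such that every LTF is $(\eta,\kappa)$-robust. Put $\kappa(\eps)=\kappa/2$. Truncating $\alpha$ to $O(\log(n/\kappa))$ bits per coordinate leaves it within $\kappa$ of $\chi_f$. Theorem~\ref{thm:alg} gives the sequential statement.

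For the parallel statement, note that the algorithm of Section~\ref{sec:alg} is a sequence of $\polylog(n/\eps)$ vector operations and calls to {\tt SmoothChow}. In {\tt SmoothChow}, process all nodes of a level simultaneously. In place of Lemma~\ref{lem:conv}, list all pairs of indices, sort them and add. This takes parallel time $\poly(B)$ and at most squares the work at each node. The work needed for such a step is known beforehand, so the budgets can be imposed on work. The analysis of Section~\ref{sec:cost} then applies with $2\gamma$ in place of $\gamma$.
\end{proof}

The simplified bounds in Theorem~\ref{thm:main} follow by considering separately the cases in which $n$ or the power of $1/\eps$ is the larger term. Any improvement of Theorem~\ref{thm:ddfs} passes directly to the input accuracy and to the output weights. For LTFs with small integer weights, the simple robustness bound of \cite{BDJ} gives the following. The corresponding result in \cite{DDFS} has running time $\poly(n/\eps)$ for $W=\poly(n)$.

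\begin{theorem}
If $f$ has integer weights with $\sum_{i=1}^n|w_i|\le W$, where $W\ge1$ is known, then Theorem~\ref{thm:formal} holds with $\kappa(\eps)=\Omega(\eps/W)$ and with $\polylog(nW/\eps)$ in place of $\polylog(n/\eps)$.
\end{theorem}

\begin{proof}
Choose $w_0\in\Z+\frac12$ with $|w_0|\le W+\frac12$, and double all the coefficients. This gives $w^*\in\R^{n+1}$ with $\|w^*\|\le5W$ and $f(x)\,w^*\cdot(1,x)\ge1$ for all $x$. Every bounded $g$ then satisfies
\[
\dist(f,g)\le w^*\cdot(\chi_f-\chi_g)\le5W\|\chi_f-\chi_g\|.
\]
So $f$ is $(\eta,\eta/(5W))$-robust for every $\eta$. Use this in place of Theorem~\ref{thm:ddfs}.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:open}

We have shown that an LTF can be recovered from its Chow parameters in time nearly linear in $n$, plus a fixed power of $1/\eps$. Three questions remain.

\begin{itemize}
\item Can the time be reduced to $(n+\eps^{-2})\cdot\polylog(n/\eps)$? It would suffice to prove Theorem~\ref{thm:range}(i) with $\gamma=2$, which is implied by the conjecture of \cite{JSS}. We were not able to prove it. The all-ones vector shows that no smaller exponent is possible in that theorem.
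\item What is the best conditional lower bound on the exponent of $1/\eps$? We prove none here.
\item How many forward computations does reconstruction need? Our bound $O(\log^{13}(1/\kappa))$ is independent of $n$, but we have not tried to optimize it, and it is too large for practical use.
\end{itemize}

\end{document}
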